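\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\Ax}{\operatorname{Ax}}
\newcommand{\Sys}{\operatorname{Sys}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\st}{\mathrm{start}}
\newcommand{\en}{\mathrm{end}}
\newcommand{\mset}[1]{\{\!\!\{#1\}\!\!\}}

\title{Weisfeiler and Leman Meet Their Smallest Witness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
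\maketitle

\begin{abstract}
By a theorem of Dvo\v r\'ak and of Dell, Grohe, and Rattan, the $k$-dimensional Weisfeiler-Leman algorithm distinguishes two graphs exactly if some graph $F$ of tree width at most $k$ has a different number of homomorphisms to them. We determine how large $F$ has to be. For $n$-vertex graphs and every fixed $k\ge2$, the worst-case answer is $2^{\Theta(n^{k-1})}$ vertices, and for trees it is $2^{\Theta(n)}$. The previous bounds were $2^{O(n^{k+1})}$ and, for $k\ge3$, $2^{\Omega(n^{k/2})}$.

On the graphs that we construct, the algorithm needs $\Omega(n^{k-1})$ refinement rounds. This improves the lower bound $\Omega(n^{k/2})$ and matches the known upper bound, so it settles the iteration number in every fixed dimension up to a constant factor.
\end{abstract}

\section{Introduction}

Lov\'asz~\cite{lov} showed that any two non-isomorphic graphs $G$ and $H$ have a \emph{witness}, by which we mean a graph $F$ whose homomorphism counts $\Hom(F,G)$ and $\Hom(F,H)$ differ. If $G$ and $H$ have at most $n$ vertices, then his proof yields a witness with at most $n$ vertices. Such a witness may be hard to verify, because counting homomorphisms is hard. It is therefore natural to look for witnesses in the class $\cT_k$ of graphs of tree width at most $k$, where counting takes polynomial time. Dvo\v r\'ak~\cite{dvo} and Dell, Grohe, and Rattan~\cite[Theorems~1 and~3]{dgr} proved that there is a witness in $\cT_k$ if and only if the $k$-dimensional Weisfeiler-Leman algorithm ($k$-WL) distinguishes $G$ and $H$.

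This characterization involves infinitely many graphs $F$, and one would like to know which of them are needed. Seppelt~\cite{sep} proved that those with $2^{O(n^{k+1})}$ vertices suffice. Lichter and Vinall-Smeeth~\cite{lvs} recently showed that, for $k\ge3$, witnesses with $2^{\Omega(n^{k/2})}$ vertices can be necessary.

A similar gap appears in an older problem, the \emph{iteration number} of $k$-WL, which is the number of rounds until its coloring is stable. Lichter, Ponomarenko, and Schweitzer~\cite{lps} proved the upper bound $O(n\log n)$ for $k=2$. Grohe, Lichter, and Neuen~\cite{gln} extended it to $O(kn^{k-1}\log n)$, and D\"oring and Neuen~\cite{dn} removed the logarithmic factor. On the other side, F\"urer's lower bound $\Omega(n)$ for graphs~\cite{fur} was raised to $\Omega(n^{k/2})$ by Grohe, Lichter, Neuen, and Schweitzer~\cite{glns}.

\subsection*{Our results}

We close both gaps. Our first theorem adds a size bound to the characterization.

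\begin{theorem}\label{thm:upper}
Let $k\ge1$, and let $G$ and $H$ be graphs with at most $n$ vertices. Put $s=4^n$ if $k=1$, and $s=k^{16n^{k-1}}$ if $k\ge2$. The following are equivalent:
\begin{enumerate}[(i),nosep]
\item $\Hom(F,G)=\Hom(F,H)$ for all $F\in\cT_k$.
\item $\Hom(F,G)=\Hom(F,H)$ for all $F\in\cT_k$ with at most $s$ vertices.
\item $k$-WL does not distinguish $G$ and $H$.
\end{enumerate}
\end{theorem}

The equivalence of (i) and (iii) is the theorem of~\cite{dvo,dgr}, and the case $k=1$ is a standard dimension argument as in~\cite{sep}. Our main result says that the bound is optimal for every $k$, up to the constant factor in the exponent.

\begin{theorem}\label{thm:lower}
For every $k\ge1$ there is a constant $c_k>0$ with the following property. For all sufficiently large $n$, there are $n$-vertex graphs $G$ and $H$ that are distinguished by $k$-WL, and for which every witness in $\cT_k$ has at least
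\[
2^{c_1n}\text{ vertices if }k=1,\qquad\text{and}\qquad 2^{c_kn^{k-1}}\text{ vertices if }k\ge2 .
\]
\end{theorem}

These graphs are simple, undirected, and uncolored. They also determine the iteration number.

\begin{theorem}\label{thm:rounds}
For every fixed $k\ge2$, the largest iteration number of $k$-WL on $n$-vertex graphs is $\Theta(n^{k-1})$. Moreover, $k$-WL needs $\Omega(n^{k-1})$ rounds to distinguish the graphs of Theorem~\ref{thm:lower}.
\end{theorem}

The new part of Theorem~\ref{thm:rounds} is the lower bound for $k\ge3$. The upper bound is due to~\cite{dn}; it also follows from the lemma that we use for Theorem~\ref{thm:upper}.

The proof of Theorem~\ref{thm:upper} is algebraic. It uses chains of semisimple matrix algebras, as in~\cite{lps}, and the encoding of functions on $k$-tuples as matrices from~\cite{gln}. We apply these to spaces of homomorphism counts in place of colorings.

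For Theorem~\ref{thm:lower}, we encode a system of linear equations in the manner of Cai, F\"urer, and Immerman~\cite{cfi}. As in~\cite{glns}, the system has $k$ periodic rows that must be traversed simultaneously. As in~\cite{lvs}, a witness is forced to branch again and again along the way. In~\cite{glns}, neighboring rows share a factor of their periods, so that a row of length $n$ contributes only about $\sqrt n$ to the length of the traversal. Our rows have \emph{pairwise coprime} lengths and communicate through an alphabet of constant size. With so few letters, a row has many repetitions, and these could provide shortcuts. We rule out shortcuts by building each row through repeated substitution of words for letters. The substitution resembles Razborov's hardness condensation~\cite{raz}, and the point is that it can be iterated without any loss in width.

\section{Preliminaries}

\paragraph{Basics.}
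Graphs are finite and simple. Tree decompositions are rooted. A graph $F\in\cT_k$ has a tree decomposition of width at most $k$ with at most $|V(F)|$ nodes. The \emph{Strahler number} of a leaf of a rooted tree is $0$. That of an inner node is the maximum over its children, plus one if this maximum is attained at least twice. A tree whose root has Strahler number $\rho$ has at least $2^\rho$ leaves and height at least $\rho$.

\paragraph{The Weisfeiler-Leman algorithm.}
For a $k$-tuple $\bar v$ of vertices, $\bar v[w/i]$ is the tuple with $w$ in place of $v_i$. The color $C_0(\bar v)$ records the equalities and adjacencies among the entries of $\bar v$. For $k\ge2$, we let
\[
C_{r+1}(\bar v)=\Big(C_r(\bar v),\ \mset{\big(C_r(\bar v[w/1]),\dots,C_r(\bar v[w/k])\big):w\in V(G)}\Big).
\]
For $k=1$, the multiset consists of the colors of the neighbors. The algorithm \emph{distinguishes} $G$ and $H$ in round $r$ if some color of $C_r$ occurs a different number of times in the two graphs. The iteration number on $G$ is the least $r$ such that $C_r$ and $C_{r+1}$ induce the same partition of $V(G)^k$. If it is $r$, and if $G$ is distinguished from $H$ at all, then this happens by round $r+1$ (see~\cite[Section~2]{gln}).

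\paragraph{Labeled graphs.}
A \emph{labeled graph} is a graph $F$ with a tuple $\bar u$ of $k$ not necessarily distinct vertices and a tree decomposition of width at most $k$ whose root bag is $\{u_1,\dots,u_k\}$. It is \emph{atomic} if it has no other vertices and no other bags. Given $G$ and $H$, let $\Omega=V(G)^k\sqcup V(H)^k$. The function $h_F\colon\Omega\to\CC$ maps $\bar v$ to the number of homomorphisms that send $\bar u$ to $\bar v$. Its sum over $V(G)^k$ is $\Hom(F,G)$, and likewise for $H$.

Besides the pointwise product of functions on $\Omega$, we use the \emph{extension}
\[
\ext(f_1,\dots,f_k)(\bar v)=\sum_w\prod_{i=1}^kf_i(\bar v[w/i]).
\]
Here $w$ ranges over the graph that contains $\bar v$ if $k\ge2$, and over the neighbors of $v_1$ if $k=1$. Both operations can be carried out on labeled graphs. For a product, identify the two labeled tuples and merge the root bags. For an extension, take new vertices $u_1,\dots,u_k,w$ and identify the labeled tuple of $F_i$ with $\bar u[w/i]$; if $k=1$, also add the edge $u_1w$. The old roots become children of the bag $\{u_1,\dots,u_k,w\}$, which is placed below the new root. If an identification creates a loop, the function is zero and we discard the result. For $k\ge2$, the result of either operation has at most as many vertices as its arguments together.

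\section{Homomorphisms from small graphs}

We start with a well-known way to express colors by homomorphism counts (compare~\cite{dvo,fss}).

\begin{lemma}\label{lem:colors}
Let $Z_0\subseteq Z_1\subseteq\cdots$ be subspaces of $\CC^\Omega$ that are closed under pointwise products. Suppose that $Z_0$ contains $h_F$ for all atomic $F$, and that extensions of functions in $Z_r$ lie in $Z_{r+1}$. If $k$-WL distinguishes $G$ and $H$ in round $r$, then some function in $Z_r$ has different sums over $V(G)^k$ and $V(H)^k$.
\end{lemma}

\begin{proof}
We show that $Z_r$ contains the indicator function of every color of $C_r$. Since $Z_r$ contains the constants and is closed under products, it suffices by interpolation that $Z_r$ separates tuples of different colors. For $r=0$, the atomic graphs do this. For the inductive step, the extensions of indicator functions of colors of $C_r$ are the multiplicities in the multiset that defines $C_{r+1}$.
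\end{proof}

\begin{corollary}\label{cor:height}
If $k$-WL distinguishes $G$ and $H$ in round $r$, then some witness has a tree decomposition of width at most $k$ and height at most $2r$.
\end{corollary}

\begin{proof}
Let $Z_r$ be spanned by the $h_F$ whose decomposition has height at most $2r$.
\end{proof}

\begin{lemma}\label{lem:algebra}
Let $W_0\subseteq W_1\subseteq\cdots$ be subspaces of $\CC^{d\times d}$ that contain the identity matrix and are closed under conjugate transposition. Suppose that $XY\in W_{r+1}$ for all $X,Y\in W_r$. Then $W_r=W_{r+1}$ for some $r<8d$.
\end{lemma}

\begin{proof}
All algebras in this proof contain the identity matrix and are closed under conjugate transposition, so they are semisimple. Let $a(\cA)$ be the length of $\CC^d$ as an $\cA$-module, and let $b(\cA)$ be the number of simple $\cA$-modules up to isomorphism. Each of them occurs in $\CC^d$. Hence $\Phi(\cA)=2a(\cA)-b(\cA)$ lies between $1$ and $2d-1$.

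Consider algebras $\cA\subsetneq\cA'$, and put $\Delta=\Phi(\cA)-\Phi(\cA')$. Let $U_1,U_2,\dots$ be the simple $\cA'$-modules, and let $d_i$ be the length of $U_i$ over $\cA$. The numbers $D=\sum_i(d_i-1)$ and $D'=\sum_id_i-b(\cA)$ are nonnegative. We have $a(\cA)-a(\cA')\ge D$ and $b(\cA')-b(\cA)=D'-D$, so $\Delta\ge D+D'$. As an $\cA$-$\cA$-bimodule, $\cA'\cong\bigoplus_iU_i\otimes U_i^*$ has length $\sum_id_i^2$, and $\cA$ has length $b(\cA)$. Thus $\cA'/\cA$ has length
\[
\ell=\sum_id_i(d_i-1)+D'\le D(D+1)+D'\le\Delta^2+\Delta .
\]
In particular, $\Delta\ge1$ and $2\ell+1\le8^\Delta$.

Now suppose that $\cA\subseteq W_r\ne W_{r+1}$, and let $\cA'$ be generated by $W_{r+1}$. The spans of the sets $\cA(W_{r+1}\cA)^j$, for $j\ge0$, are bimodules that grow strictly until they reach $\cA'$. So $\cA'$ is spanned by products of $2\ell+1\le2^{3\Delta}$ elements of $W_{r+1}$. Multiplying along a balanced binary tree gives $\cA'\subseteq W_{r+1+3\Delta}\subseteq W_{r+4\Delta}$.

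Start with the scalar matrices in $W_0$ and repeat this step as long as $W_r\neq W_{r+1}$. The numbers $\Delta$ add up to at most $2d-2$, so we stop at some $r\le8d-8$.
\end{proof}

For $k\ge2$, we identify $f\in\CC^\Omega$ with a matrix indexed by $V(G)^{k-1}\sqcup V(H)^{k-1}$, following~\cite{gln}. The entry in row $(\bar v,a)$ and column $(\bar v,b)$ is $f(\bar v,a,b)$, where $\bar v$ is a $(k-2)$-tuple and $a,b$ lie in the same graph. All other entries are zero. The identity matrix is the indicator function of $v_{k-1}=v_k$, transposition swaps the last two arguments, and the matrix product of $f$ and $g$ is $\ext(1,\dots,1,g,f)$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The implication (iii)$\Rightarrow$(i) is in~\cite{dvo,dgr}, and (i)$\Rightarrow$(ii) is trivial. We prove (ii)$\Rightarrow$(iii). Let $\cF_0$ be the set of atomic labeled graphs. Obtain $\cF_{r+1}$ from $\cF_r$ by adding all products of two members and all extensions of $k$ members, and then closing under permutations of the labels. Let $W_r$ be spanned by the $h_F$ with $F\in\cF_r$.

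For $k=1$, the graphs in $\cF_r$ have at most $2^r$ vertices, and $W_r=W_{r+1}$ for some $r<2n$ because $|\Omega|\le2n$. For $k\ge2$, they have at most $k^{r+1}$ vertices, and Lemma~\ref{lem:algebra} gives $W_r=W_{r+1}$ for some $r<16n^{k-1}$. In both cases, the graphs in $\cF_r$ have at most $s$ vertices, and by multilinearity $W_r$ is closed under products and extensions. If $k$-WL distinguishes $G$ and $H$, then Lemma~\ref{lem:colors}, with every $Z_j$ equal to $W_r$, yields a witness in $\cF_r$.
\end{proof}

\section{Homomorphisms from trees}\label{sec:trees}

We now develop the tools for Theorem~\ref{thm:lower} and apply them to $k=1$.

\subsection{Graphs from linear equations}

Let $\FF$ be a finite field of characteristic $2$. Variables take values in $\FF^2$. A \emph{form} is an expression $c+\sum_\xi\lambda_\xi\cdot\xi$, where $\xi$ ranges over variables, $c\in\FF$, $\lambda_\xi\in\FF^2$, and the dot is the standard bilinear product. A \emph{gate} $u$ consists of a finite set of variables, its \emph{scope}, and a space $\Ax(u)$ of forms in these variables, its \emph{axioms}, that have a common zero. A set $P$ of gates \emph{sees} the variables in their scopes, and $\Lin(P)$ is the space of forms in these variables.

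A finite set of gates defines three graphs. The vertices of $B$ are the gates, and two distinct gates are adjacent if their scopes meet. The vertices of $H$ are the pairs $(u,\alpha)$, where $\alpha$ is an assignment to the scope of $u$ at which all axioms of $u$ vanish. We join $(u,\alpha)$ and $(u',\alpha')$ if $uu'\in E(B)$ and the assignments agree on their common variables. The graph $G$ is defined in the same way after deleting all constant terms from the axioms. Note that $|V(G)|=|V(H)|$.

A homomorphism $\varphi\colon F\to B$ defines a linear system $\Sys(\varphi)$. Every $v\in V(F)$ has its own copy of the scope of $\varphi(v)$, on which the axioms of $\varphi(v)$ must vanish. If $vv'\in E(F)$, then the copies of any common variable at $v$ and $v'$ must be equal. The next observation is a variant of one by Roberson~\cite{rob}.

\begin{lemma}\label{lem:cfi}
A graph $F$ is a witness for $G$ and $H$ if and only if $\Sys(\varphi)$ is unsolvable for some homomorphism $\varphi\colon F\to B$.
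\end{lemma}

\begin{proof}
The homomorphisms $F\to H$ that project to $\varphi$ are the solutions of $\Sys(\varphi)$. Those to $G$ are the solutions of the associated homogeneous system. The two numbers are equal if $\Sys(\varphi)$ is solvable, and otherwise the first is smaller. Sum over $\varphi$.
\end{proof}

We bound witnesses from below by Strahler numbers, as is common for tree-like resolution.

\begin{lemma}\label{lem:strahler}
Suppose that we have a nonempty set of \emph{states} of level $\rho$ for each $\rho\in\{0,\dots,R\}$, and a subspace $E_S(P)\subseteq\Lin(P)$ for each state $S$ and each set $P$ of at most $k+1$ gates. Suppose that for all $Q\subseteq P$:
\begin{enumerate}[label=\textup{(E\arabic*)},nosep,leftmargin=3em]
\item $E_S(\emptyset)=0$, $E_S(Q)\subseteq E_S(P)$, and $\Ax(u)\subseteq E_S(P)$ for all $u\in P$.
\item $E_S(P)\subseteq E_{S'}(P)$ whenever $S'$ has a higher level than $S$.
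\item Every $f\in E_S(P)\cap\Lin(Q)$ lies in $E_{S'}(Q)$ for some $S'$ of the same level as $S$.
\end{enumerate}
Then, in every tree decomposition of width at most $k$ of a witness, the root has Strahler number greater than $R$.
\end{lemma}

\begin{proof}
Choose $\varphi$ such that $\Sys(\varphi)$ is unsolvable. Then the constant $1$ is a sum of terms, one for each vertex and each edge of $F$. A vertex term is a copy of an axiom, and an edge term is a linear combination of the equalities for that edge. Assign each term to a node whose bag contains its vertex or edge.

For a node $\nu$, add up the terms assigned to the subtree at $\nu$. This sum differs from the sum of all other terms by a constant. So it only involves copies at vertices that lie both in the bag of $\nu$ and in the bag of its parent. Let $Q_\nu$ be the image of these vertices under $\varphi$, with $Q_\nu=\emptyset$ at the root. Replacing each copy by the original variable turns the sum into a form $f_\nu\in\Lin(Q_\nu)$, and it makes all edge terms vanish. Thus $f_\nu$ is the sum of the forms at the children of $\nu$ and of axioms of gates in $P_\nu$, the image of the bag of $\nu$.

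We claim that if $\nu$ has Strahler number $\rho\le R$, then $f_\nu\in E_S(Q_\nu)$ for some $S$ of level $\rho$. At most one child of $\nu$ has Strahler number $\rho$. If there is one, let $S$ be the state that induction provides for it, and otherwise let $S$ be any state of level $\rho$. By (E1) and (E2), we have $f_\nu\in E_S(P_\nu)$, and (E3) gives the claim. At the root, $f_\nu=1\notin E_S(\emptyset)$.
\end{proof}

\subsection{The chain}

Let $N\ge2$ and $L\ge3$. The \emph{chain} is a directed graph made of vertices $h_{-N},\dots,h_{N+1}$, called \emph{hubs}, and internally disjoint directed paths of length $L$, called \emph{tracks}. For $-N\le t\le N$, two tracks $(t,1)$ and $(t,2)$ lead from $h_t$ to $h_{t+1}$. The \emph{start track} leads from a new vertex $s$ to $h_0$, and the \emph{end track} leads from $h_N$ to a new vertex $z$.

Each track $\tau$ carries a subspace $\Lambda_\tau\subseteq\FF^2$. We require that $\Lambda_\st=\FF^2$, that all other spaces are one-dimensional, and that distinct tracks at a common hub have distinct spaces. Fix $\delta\in\FF^2$ with $\Lambda_\en\cdot\delta\ne0$. Put $\delta_b=\delta$ for the vertices $b$ of the end track, including $h_N$, and $\delta_b=0$ for all others.

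The idea is that a track $\tau$ transports the components $\Lambda_\tau$ of a vector. To move a whole vector from one hub to the next, both tracks are needed. This leads to the following tree $U$. Its nodes are the directed paths of positive length that end in $z$ and use no track $(t,j)$ with $t<0$. The parent of a path is obtained by deleting its first edge. The leaves are the paths that begin at $s$.

\begin{lemma}\label{lem:unfold}
There are no vectors $X_\nu,X'_\nu\in\FF^2$, for $\nu\in V(U)$, that satisfy all of the following conditions: $X_\nu=0$ at every leaf; $X'_\nu=X_\mu$ if $\mu$ is the parent of $\nu$; $\Lambda_\tau\cdot(X_\nu+X'_\nu)=0$ if the first edge of $\nu$ lies on $\tau$; and $\Lambda_\en\cdot(X'_\nu+\delta)=0$ at the root.
\end{lemma}

\begin{proof}
We show that $X_\nu=0$ whenever $\nu$ begins at a hub $h_t$. For $t=0$, follow the start track. For $t>0$, induction and the two tracks from $h_{t-1}$ show that $X_\nu$ is orthogonal to two distinct lines. Following the end track now gives $\Lambda_\en\cdot X'_\nu=0$ at the root, which contradicts $\Lambda_\en\cdot\delta\neq0$.
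\end{proof}

We next define the states. For $0\le\rho\le N-2$, let $S_\rho$ consist of the start track, the end track, and all tracks $(t,j)$ with $-\rho\le t<\rho$. The four tracks $(\rho,j)$ and $(-\rho-1,j)$ are the \emph{outward} tracks of level $\rho$. Their \emph{exits} are their edges at $h_\rho$ and at $h_{-\rho}$, respectively. A \emph{state of level $\rho$} is a set $S=S_\rho\cup\{\tau\}$, where $\tau$ is an outward track. It is contained in every state of higher level.

For a vertex $b$ of the chain, let $A_S(b)$ be the sum of the spaces of the tracks in $S$ that contain $b$. Note that $A_S(h_{\pm\rho})=\FF^2$ for all states of level $\rho$. An edge $bb'$ on a track $\tau$ is \emph{balanced} for $S$ if any two of the three spaces $A_S(b)$, $A_S(b')$, and $\Lambda_\tau$ have the same intersection, and if $\delta_b=\delta_{b'}$ unless this intersection is zero.

\begin{lemma}\label{lem:balanced}
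For a state $S$ of level $\rho$, all edges are balanced except for the exits of the three outward tracks outside $S$.
\end{lemma}

\begin{proof}
Consider an edge $bb'$ on $\tau$, where $b'$ is an inner vertex of $\tau$. If $\tau\in S$, then $A_S(b')=\Lambda_\tau\subseteq A_S(b)$. Also $\delta_b=\delta_{b'}$, because the end track is disjoint from the other tracks in $S$.

If $\tau\notin S$, then $A_S(b')=0$, and we need $A_S(b)\cap\Lambda_\tau=0$. This is clear if $b$ is not a hub. If $b=h_t$ with $|t|\le\rho$, then the edge is an exit. Every other hub lies on at most one track in $S$, and the space of that track is a line different from $\Lambda_\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower} for $k=1$}

Take $L=3$ and the field with four elements. The space $\FF^2$ has five lines. Assign four of them to the tracks $(t,j)$ according to $j$ and the parity of $t$, and the fifth to the end track. There is a variable $x_b$ for every vertex $b$ of the chain. An edge $bb'$ on $\tau$ is a gate with scope $\{x_b,x_{b'}\}$ and axioms $\Lambda_\tau\cdot(x_b+x_{b'})$. The \emph{start gate} has scope $\{x_s\}$ and axioms $\FF^2\cdot x_s$, and the \emph{end gate} has scope $\{x_z\}$ and axioms $\Lambda_\en\cdot(x_z+\delta)$.

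Map every node of $U$ to its first edge. Attach to each leaf a new vertex that is mapped to the start gate, and to the root one that is mapped to the end gate. By Lemmas~\ref{lem:cfi} and~\ref{lem:unfold}, the resulting tree is a witness.

For $|P|\le2$, let $E_S(P)$ be spanned by the axioms of the edges in $P$ and the forms $\lambda\cdot(x_b+\delta_b)$, where $P$ sees $x_b$ and $\lambda\in A_S(b)$. Conditions (E1) and (E2) are immediate. For (E3), we may assume that $Q=P\setminus\{u\}$. Write $f\in E_S(P)\cap\Lin(Q)$ as a sum of generators, with one term for each edge and each vertex. If $u$ is not an edge or its term is zero, then the vertices that $Q$ does not see have zero terms, and $f\in E_S(Q)$.

So let $u=bb'$ lie on $\tau$ and contribute $\gamma\cdot(x_b+x_{b'})$ with $\gamma\ne0$. The set $Q$ misses at least one end of $u$. Every end that it misses has $\gamma$ in its space $A_S$, since its variable cancels. If $u$ is balanced, it follows that $\gamma\in A_S(b)\cap A_S(b')$ and $\delta_b=\delta_{b'}$. We can then absorb the term of $u$ into the terms of $b$ and $b'$, and we are in the previous case. Otherwise $u$ is the exit of $\tau\notin S$. Its inner end has space $0$, so it is seen by $Q$. Hence $P$ consists of two edges of $\tau$, and the only vertex with nonzero space that $P$ sees is $h_{\pm\rho}$. We may therefore replace $S$ by $S_\rho\cup\{\tau\}$, for which $u$ is balanced.

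By Lemma~\ref{lem:strahler}, every witness in $\cT_1$ has at least $2^{N-1}$ vertices. The graphs $G$ and $H$ have $O(N)$ vertices. Choose $N=\Theta(n)$ such that they have at most $n$, and pad both with isolated vertices. Padding does not change the set of connected witnesses, and every witness has a component that is a witness. \qed

\section{Homomorphisms from bounded tree width}\label{sec:tw}

Fix $k\ge2$, and put $K=k+1$ and $L=2K$. We represent a chain with $N=\Theta(n^{k-1})$ inside a product of $k$ rows of size $O(n)$. All implied constants may depend on $k$.

\subsection{Rows without shortcuts}

A \emph{lettered graph} is an oriented simple graph in which every edge has a letter, and edges with a common end have different letters. Paths and distances ignore the orientation unless we say otherwise. We use a variable $x_a$ for every vertex and a variable $y_e$ for every letter. For an edge $g=aa'$ with letter $e$, let
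\[
[g]=x_a+x_{a'}+y_e ,
\]
which in this subsection is a formal sum over $\FF_2$. For a set $Y$ of edges, $[Y]=\sum_{g\in Y}[g]$, and $\Lin_2(Y)$ is the $\FF_2$-span of the variables of the edges in $Y$.

A \emph{local theory} assigns a subspace $T(P)\subseteq\Lin_2(P)$ to every set $P$ of at most $K$ edges, such that:
\begin{enumerate}[label=(T\arabic*),nosep,leftmargin=3em]
\item $[g]\in T(P)$ for all $g\in P$.
\item $T(Q)=T(P)\cap\Lin_2(Q)$ for all $Q\subseteq P$.
\item $T(P)$ contains no element $x_a$, and no element $x_a+x_{a'}$ with $a\ne a'$.
\end{enumerate}
Thus one cannot derive that two vertices have the same value while looking at only $K$ edges at a time. The next two lemmas are proved in Appendix~\ref{app}.

Let $M$ be a set of words over a new alphabet, such that each word consists of at least $2K$ pairwise distinct letters and any two words share at most one letter. Give each word a letter of the lettered graph $\Gamma$ as its \emph{parent}. A \emph{substitution} replaces every edge $g$ of $\Gamma$ by one or more internally disjoint directed paths from its tail to its head. These paths are called \emph{strands}, and they spell distinct words whose parent is the letter of $g$. We require the result to be a lettered graph.

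\begin{lemma}\label{lem:subst}
If $\Gamma$ has a local theory, then so does every graph obtained from it by a substitution. If the words are pairwise disjoint, then the new theory can be chosen to satisfy:
\begin{enumerate}[label=\textup{(T4)},nosep,leftmargin=3em]
\item Every nonzero element of $T(P)$ with at most two vertex variables equals $[Y]$ for a path $Y$ whose letters are pairwise distinct.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cycles}
There is a finite alphabet $\Sigma$, depending only on $K$, such that every directed cycle of length $m\ge3$ has a lettering over $\Sigma$ with a local theory. Adding a pendant edge with a fresh letter to a lettered graph preserves the existence of a local theory.
\end{lemma}

\subsection{The construction}

For a large integer $q$, put $m_i=1+(q+i)\,k!$ for $1\le i\le k$. These numbers are pairwise coprime: a common prime divisor of $m_i$ and $m_j$ divides $(i-j)\,k!$ and hence $k!$, which is impossible. Let $N$ be the largest integer with $2N+1<m_1\cdots m_{k-1}$.

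Letter the cycle on $\mathbb Z/m_i$ according to Lemma~\ref{lem:cycles}. Let $\ell_i(a)$ be the letter of the edge from $a$ to $a+1$, and let $\Sigma_i$ be the set of letters that occur. Add pendant edges from $s$ to $0$ and from $N\bmod m_i$ to $z$, with fresh letters. A \emph{type} is one of the symbols $\st$ and $\en$, or a pair $(\sigma,j)$ with $\sigma\in\Sigma_1\times\dots\times\Sigma_k$ and $j\in\{1,2\}$. The word of a type $\pi$ is $(\pi,1)(\pi,2)\cdots(\pi,L)$.

The \emph{row} $\Gamma_i$ is the result of the following substitution. The edge from $a$ to $a+1$ receives one strand for each type $(\sigma,j)$ with $\sigma_i=\ell_i(a)$. The two pendant edges receive strands of types $\st$ and $\en$. All rows use the same letters $(\pi,p)$, and each has $O(q)$ edges. By Lemmas~\ref{lem:subst} and~\ref{lem:cycles}, each row has a local theory $T^i$ that satisfies (T4). Distinct strands of the same type in a row are disjoint, so distinct edges with the same letter have distance at least $L$.

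We now represent the chain. The hub $h_t$ has coordinate $t\bmod m_i$ in row $i$. Put $\sigma(t)=(\ell_1(t),\dots,\ell_k(t))$. The track $(t,j)$ has type $(\sigma(t),j)$, and in each row it follows the strand of this type from $t$ to $t+1$. The start and end tracks follow the strands of types $\st$ and $\en$. In this way, a vertex $b$ of the chain has coordinates $b_1,\dots,b_k$, and an edge $\beta$ has coordinates $\beta_1,\dots,\beta_k$, which all carry the same letter.

Choose $\FF$ large enough to assign distinct lines $\Lambda_\pi\subseteq\FF^2$ to all types other than $\st$, and put $\Lambda_\st=\FF^2$. A track gets the space of its type. Since $\sigma(t-1)\ne\sigma(t)$, the tracks at a hub have distinct spaces.

\begin{lemma}\label{lem:crt}
Let $b$ and $b'$ be vertices of the chain.
\begin{enumerate}[(a),nosep]
\item If $b_i=b'_i$ for $k-1$ values of $i$, then $b=b'$.
\item If $b\ne b'$, and if $b_i$ and $b'_i$ are equal or adjacent for $k-1$ values of $i$, then $b$ and $b'$ are adjacent in the chain. In particular, they differ in every coordinate.
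\item Suppose that $A_S(b)\ne0$ for some state $S$, and that every $b_i$ is incident with an edge $\beta_i$ with the same letter $e$. Then $\beta_1,\dots,\beta_k$ are the coordinates of an edge of the chain at $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define the \emph{position} of a vertex of a row to be ``hub'' for the vertices of the original cycle, $s$ or $z$ for these two vertices, and $(\pi,p)$ for the $p$th inner vertex of a strand of type $\pi$. All coordinates of a vertex of the chain have the same position. Adjacent vertices have different positions, and a vertex that is not a hub has at most one neighbor in each position.

(a) The vertices $b$ and $b'$ have the same position. If it belongs to the start or end track only, we are done. Otherwise they are hubs $h_t$ and $h_{t'}$, or corresponding vertices of tracks $(t,j)$ and $(t',j)$. Now $t\equiv t'$ modulo $k-1$ of the numbers $m_i$, and $|t-t'|\le2N+1$. Hence $t=t'$.

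(b) By (a), the positions differ. So the coordinates are adjacent in the given rows, and we may assume that $b$ is not a hub. Then $b$ has a neighbor $b''$ in the chain with the position of $b'$. It agrees with $b'$ in the given rows, so $b''=b'$ by (a).

(c) This is clear if $b$ is not a hub. Otherwise $b=h_t$ with $-N<t\le N$. If $e=((\sigma,j),1)$, then $\sigma=\sigma(t)$, and if $e=((\sigma,j),L)$, then $\sigma=\sigma(t-1)$. If $e=(\st,L)$ or $e=(\en,1)$, then $t$ is congruent to $0$ or to $N$, respectively, modulo all $m_i$, and so equal to it. In each case, a track at $h_t$ has an edge at $h_t$ with letter $e$. Its coordinates are the $\beta_i$, because the edges at $b_i$ have distinct letters.
\end{proof}

Each row $i$ has its own variables $x^i_a$ and $y^i_e$, now with values in $\FF^2$. A \emph{cross} is a letter $e=(\pi,p)$ or a vertex $b$ of the chain. It has one variable in every row, namely $y^i_e$ or $x^i_{b_i}$. We put
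\[
X_e=\sum_{i=1}^ky^i_e,\qquad X_b=\delta_b+\sum_{i=1}^kx^i_{b_i},\qquad A_S(e)=\Lambda_\pi .
\]
There are two kinds of gates.
\begin{itemize}[nosep]
\item Every edge $g$ of every row is a \emph{row gate}. Its scope consists of its three variables, and its axioms are $\FF^2\cdot[g]$.
\item Every cross $c$ that is a letter, $s$, or $z$ has a \emph{global gate}. Its scope consists of the $k$ variables of $c$, and its axioms are $A_S(c)\cdot X_c$. For these crosses, $A_S(c)$ does not depend on $S$.
\end{itemize}
Two distinct gates share at most one variable, and the variables of a global gate belong to no cross other than its own. Let $G$ and $H$ be the graphs defined by these gates.

\begin{lemma}\label{lem:witness}
The graphs $G$ and $H$ have a witness in $\cT_k$.
\end{lemma}

\begin{proof}
For every node $\nu$ of $U$ with first edge $\beta$, take vertices $(\nu,1),\dots,(\nu,k)$ and map $(\nu,i)$ to the row gate $\beta_i$. Join $(\nu,i)$ to $(\mu,i)$ if $\mu$ is the parent of $\nu$. Add a common neighbor of $(\nu,1),\dots,(\nu,k)$ and map it to the global gate of the letter of $\beta$. If $\nu$ is a leaf or the root, add a second common neighbor and map it to the gate of $s$ or $z$, respectively.

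Given a solution of the resulting system, let $X_\nu$ be the sum over $i$ of the values at $(\nu,i)$ of the tail of $\beta_i$. Define $X'_\nu$ in the same way for the heads. These vectors contradict Lemma~\ref{lem:unfold}, so our graph is a witness.

To decompose it, give each $\nu$ the bag $\{(\nu,1),\dots,(\nu,k)\}$, and attach a bag of size $k+1$ for each common neighbor. Between $\mu$ and its child $\nu$, insert the bags $\{(\nu,1),\dots,(\nu,i),(\mu,i),\dots,(\mu,k)\}$ for $i=1,\dots,k$.
\end{proof}

\subsection{Forgetting a gate}

For every global gate and every $i$, fix an edge of $\Gamma_i$ that contains the variable of this gate in row $i$. Let $P$ be a set of at most $K$ gates. Let $P^i$ consist of its gates from row $i$ and of the edges of $\Gamma_i$ fixed for its global gates. Let $T_i(P)$ be spanned by the forms $\lambda\cdot f$, where $\lambda\in\FF^2$ and where $f\in T^i(P^i)$ involves only variables seen by $P$. This amounts to a tensor product with $\FF^2$ over $\FF_2$, which preserves intersections. So (T2) gives
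\begin{equation}\label{eq:restrict}
T_i(Q)=T_i(P)\cap\Lin(Q)\qquad\text{for }Q\subseteq P .
\end{equation}

\begin{lemma}\label{lem:small}
If $P$ has no gate from row $i$, then $T_i(P)=0$. If at most two gates of $P$ have variables in row $i$, then $T_i(P)$ is spanned by the axioms of the gates of $P$ from row $i$.
\end{lemma}

\begin{proof}
Let $f\in T^i(P^i)$ involve only variables seen by $P$. In the first case, its vertex variables are among $x^i_s$ and $x^i_z$. If $f\ne0$, then by (T4) it contains all letters of a path from $s$ to $z$, and these are distinct. There are more than $K$ of them, which is impossible in $\Lin_2(P^i)$.

In the second case, add $[g]$ to $f$ as long as $f$ contains both ends of some gate $g\in P$ from row $i$. This lowers the number of vertex variables, so it terminates. Afterwards, each gate sees at most one vertex variable of $f$. If $f\ne0$, then $f=[Y]$ for a path $Y$ as in (T4), and each of the two gates sees one end of $Y$. In particular, neither is the global gate of a letter. So each letter of $Y$ is the letter of a row gate $g\in P$, and $Y$ has at most two edges. The edge of $Y$ with the letter of $g$ has distance at most $1$ from $g$, and hence equals $g$. Thus $Y\subseteq P$.
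\end{proof}

A cross is \emph{visible} in $P$ if $P$ sees all its variables. In that case, either its global gate belongs to $P$, or all its variables are seen by row gates of $P$. We define
\[
E_S(P)=\sum_{i=1}^kT_i(P)+\spn\{\lambda\cdot X_c:\ c\text{ is visible in }P,\ \lambda\in A_S(c)\}.
\]
Conditions (E1) and (E2) are immediate. The next lemma is the main step.

\begin{lemma}\label{lem:forget}
The spaces $E_S(P)$ satisfy \textup{(E3)}.
\end{lemma}

\begin{proof}
We may assume that $Q=P\setminus\{u\}$. Let $S$ have level $\rho$, let $f\in E_S(P)\cap\Lin(Q)$, and write
\begin{equation}\label{eq:rep}
f=\sum_if_i+\sum_{c\text{ visible in }P}\lambda_c\cdot X_c,\qquad f_i\in T_i(P),\quad\lambda_c\in A_S(c).
\end{equation}
Call $c$ \emph{lost} if $\lambda_c\ne0$ and $c$ is not visible in $Q$. If no cross is lost, then every $f_i$ lies in $\Lin(Q)$, because different rows have disjoint variables. By~\eqref{eq:restrict}, we then have $f\in E_S(Q)$. So suppose that some cross is lost. We will find another representation in which none is.

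\medskip\noindent\emph{Step 1: $P$ contains a gate from every row.}
Suppose that row $i$ has none. Then $f_i=0$ by Lemma~\ref{lem:small}, and the visible crosses are those of the global gates in $P$. The lost cross must be that of $u$. Its variable in row $i$ is not seen by $Q$, and nothing in~\eqref{eq:rep} cancels it. This contradicts $f\in\Lin(Q)$.

Hence $P$ consists of one gate from each row and at most one \emph{extra} gate. By Lemma~\ref{lem:small}, we can write $\sum_if_i=\sum_g\gamma_g\cdot[g]$, where $g$ ranges over the row gates in $P$.

\medskip\noindent\emph{Step 2: the coefficient of $u$.}
Distinct visible crosses have no common variable. Indeed, this is clear unless both are vertices of the chain seen by row gates. In that case, their coordinates lie on a common edge in each of the at least $k-1$ rows with a single gate, and Lemma~\ref{lem:crt}(b) applies.

A variable that $Q$ does not see must cancel in~\eqref{eq:rep}. It occurs in at most one visible cross and in no gate of $P$ other than $u$. Every lost cross has such a variable. So the following holds for any representation:
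\begin{quote}
$(*)$ If some cross is lost, then $u$ is a row gate, $\gamma_u\ne0$, and every variable of $u$ that $Q$ does not see belongs to a lost cross $c$ with $\lambda_c=\gamma_u$.
\end{quote}
Let $u$ lie in row $i$, and put $\gamma=\gamma_u$. The variables of a lost cross are all seen by row gates of $P$, because the global gates of $P$ lie in $Q$.

\medskip\noindent\emph{Step 3: an edge of the chain.}
We claim that the chain has an edge $\beta=bb'$, with letter $e$, such that $\beta_i=u$, all $\beta_j$ lie in $P$, and at least two of the crosses $b,b',e$ are lost with coefficient $\gamma$.

First suppose that every row $j\ne i$ has exactly one gate $\beta_j$ in $P$, and put $\beta_i=u$. The extra gate shares at most one variable with $u$. By $(*)$, two variables of $u$ belong to lost crosses with coefficient $\gamma$. Every $\beta_j$ contains the variables of both crosses in row $j$. If both crosses are vertices, the claim follows from Lemma~\ref{lem:crt}(b). Otherwise one is a letter and the other is a vertex $b$ with $0\ne\gamma\in A_S(b)$, and the claim follows from Lemma~\ref{lem:crt}(c).

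Now suppose that the extra gate lies in a row other than $i$. Then $Q$ sees no variable of $u$, so these variables belong to three lost crosses $b,b',e$ with coefficient $\gamma$. By Lemma~\ref{lem:crt}(b), the vertices $b$ and $b'$ form an edge $\beta$ of the chain. We have $\beta_i=u$, so its letter is $e$. In every row $j$, the three variables of $\beta_j$ are seen by at most two gates of $P$. One of these gates contains two of them and therefore equals $\beta_j$.

\medskip\noindent\emph{Step 4: removing $u$.}
We may assume that $\beta$ is balanced. Otherwise it is the exit of an outward track $\tau\notin S$, by Lemma~\ref{lem:balanced}. The only visible crosses are $b$, $b'$, letters, and possibly $s$ or $z$. To see this, look at a row in which $P$ has a single gate, and recall that visible crosses are disjoint. One end of $\beta$ is $h_{\pm\rho}$, whose space is $\FF^2$ for every state of level $\rho$, and the other end has space $0$ for $S$. So~\eqref{eq:rep} remains valid if we replace $S$ by $S_\rho\cup\{\tau\}$, for which $\beta$ is balanced.

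The vector $\gamma\ne0$ lies in two of the spaces $A_S(b)$, $A_S(b')$, and $A_S(e)$. Since $\beta$ is balanced, it lies in all three, and $\delta_b=\delta_{b'}$. Consequently,
\[
\gamma\cdot X_b+\gamma\cdot X_{b'}+\gamma\cdot X_e+\sum_{j=1}^k\gamma\cdot[\beta_j]=0 .
\]
All three crosses are visible in $P$. Adding this identity to~\eqref{eq:rep} thus gives a representation of $f$ with $\gamma_u=0$. By $(*)$, it has no lost cross.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:lower} and~\ref{thm:rounds}}

\begin{proof}[Proof of Theorem~\ref{thm:lower} for $k\ge2$]
There are $O(q)$ gates, and the field and the scopes have bounded size. So we can choose $q=\Theta(n)$ such that $G$ and $H$ have at most $n$ vertices, and then $N=\Theta(n^{k-1})$. We pad the graphs with isolated vertices as before. By Lemma~\ref{lem:witness} and Theorem~\ref{thm:upper}, $k$-WL distinguishes them. By Lemmas~\ref{lem:strahler} and~\ref{lem:forget}, the root of every tree decomposition of width at most $k$ of a connected witness has Strahler number at least $N-1$. Hence every witness in $\cT_k$ has at least $2^{N-1}$ vertices.
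\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounds}]
Suppose that $k$-WL distinguishes these graphs in round $r$. By Corollary~\ref{cor:height}, some witness has a tree decomposition of width at most $k$ and height at most $2r$. Restricting it to a component, we may assume that the witness is connected. Its Strahler number is at least $N-1$, so $r\ge(N-1)/2$. It follows that the iteration number on $G$ is at least $(N-3)/2=\Omega(n^{k-1})$.

For the upper bound, consider a single $n$-vertex graph, and let $W_r$ be spanned by the indicator functions of the colors of $C_r$. View them as matrices of order $n^{k-1}$. The color of a tuple determines whether $v_{k-1}=v_k$, and by induction it determines the colors of the permutations of the tuple. Moreover, extensions of functions in $W_r$ lie in $W_{r+1}$. So Lemma~\ref{lem:algebra} bounds the iteration number by $8n^{k-1}$.
\end{proof}

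\section{Conclusions}

For every fixed $k$, we have determined up to a constant factor both the logarithm of the size of the graphs that are needed to capture $k$-WL by homomorphism counts and, for $k\ge2$, the number of rounds that the algorithm may take. The dependence on $k$ remains open. Our alphabets grow quickly with $k$, and the constants $c_k$ are far from those of the upper bounds.

It would also be interesting to know how fast the two quantities drop when graphs that are distinguished by $k$-WL are examined in a higher dimension. For the number of rounds, they must drop: with $\lceil3(k+1)/2\rceil$ variables, quantifier depth $O(k^2n^{\lfloor k/2\rfloor+1}\log n)$ suffices~\cite{gln}. The local theories of Section~\ref{sec:tw} exist for every $K$, so they may help to find the exact trade-off.

\begin{thebibliography}{99}
\bibitem{cfi} J.-Y. Cai, M. F\"urer, and N. Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica} 12(4):389--410, 1992.
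\bibitem{dgr} H. Dell, M. Grohe, and G. Rattan. Lov\'asz meets Weisfeiler and Leman. In \emph{ICALP}, 2018. arXiv:1802.08876.
\bibitem{dn} S. D\"oring and D. Neuen. The classical Weisfeiler-Leman algorithm stabilizes in $O(n)$ rounds. arXiv:2609.17364, 2026.
\bibitem{dvo} Z. Dvo\v r\'ak. On recognizing graphs by numbers of homomorphisms. \emph{J. Graph Theory} 64(4):330--342, 2010.
\bibitem{fss} E. Fluck, T. Seppelt, and G. L. Spitzer. Going deep and going wide: Counting logic and homomorphism indistinguishability over graphs of bounded treedepth and treewidth. In \emph{CSL}, 2024.
\bibitem{fur} M. F\"urer. Weisfeiler-Lehman refinement requires at least a linear number of iterations. In \emph{ICALP}, 2001.
\bibitem{gln} M. Grohe, M. Lichter, and D. Neuen. The iteration number of the Weisfeiler-Leman algorithm. \emph{ACM Trans. Comput. Logic} 26(1), 2025. arXiv:2301.13317.
\bibitem{glns} M. Grohe, M. Lichter, D. Neuen, and P. Schweitzer. Compressing CFI graphs and lower bounds for the Weisfeiler-Leman refinements. \emph{J. ACM}, 2025.
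\bibitem{lps} M. Lichter, I. Ponomarenko, and P. Schweitzer. Walk refinement, walk logic, and the iteration number of the Weisfeiler-Leman algorithm. In \emph{LICS}, 2019.
\bibitem{lvs} M. Lichter and H. Vinall-Smeeth. An almost-tight size lower bound for bounded treewidth homomorphism-distinguishability. arXiv:2611.03579, 2026.
\bibitem{lov} L. Lov\'asz. Operations with structures. \emph{Acta Math. Acad. Sci. Hungar.} 18:321--328, 1967.
\bibitem{raz} A. Razborov. A new kind of tradeoffs in propositional proof complexity. \emph{J. ACM} 63(2), 2016.
\bibitem{rob} D. E. Roberson. Oddomorphisms and homomorphism indistinguishability over graphs of bounded degree. \emph{J. Combin. Theory Ser. B}, 2026.
\bibitem{sep} T. Seppelt. An algorithmic meta theorem for homomorphism indistinguishability. In \emph{MFCS}, 2024. arXiv:2402.08989.
\end{thebibliography}

\appendix

\section{Proofs deferred from Section~\ref{sec:tw}}\label{app}

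All sums in this appendix are over $\FF_2$.

\paragraph{Proof of Lemma~\ref{lem:subst}.}
Let $T$ be a local theory of $\Gamma$, and let $\Gamma'$ be the result of the substitution. Call the vertices and letters of $\Gamma$ \emph{old}. For a word or path $Y$, write $y(Y)$ for the sum of the variables of its letters.

We define a linear map $\theta$ on the variables of $\Gamma'$. It fixes the variables of old vertices and of new letters. If $a$ is an inner vertex of a strand with tail $a_0$, and $Y$ is the segment of the strand from $a_0$ to $a$, then $\theta(x_a)=x_{a_0}+y(Y)$. For a word $w$ with parent $e$, put $\langle w\rangle=y_e+y(w)$.

Let $P$ be a set of at most $K$ edges of $\Gamma'$. Let $P^\downarrow$ be the set of edges of $\Gamma$ whose strands contain an edge of $P$, and let $M(P)$ be the set of words of the strands that contain an edge of $P$. Both sets have at most $K$ elements. Define $T'(P)$ as the space of all $f\in\Lin_2(P)$ for which
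\begin{equation}\label{eq:cert}
\theta(f)+\sum_{w\in J}\langle w\rangle\in T(P^\downarrow)\qquad\text{for some }J\subseteq M(P).
\end{equation}
In particular, all new letters must cancel in~\eqref{eq:cert}. Every $w\in M(P)$ has at least $2K-(K-1)=K+1$ letters that occur in no other word of $M(P)$. We call them \emph{exclusive}.

\emph{(T1).} Let $g'\in P$ lie on a strand that spells $w$ and replaces $g$. If $g'$ is not the last edge of the strand, then $\theta([g'])=0$. If it is, then $\theta([g'])+\langle w\rangle=[g]$.

\emph{(T2).} Clearly $T'(Q)\subseteq T'(P)$ for $Q\subseteq P$. Conversely, let $f\in\Lin_2(Q)$ satisfy~\eqref{eq:cert}. All new letters in $\theta(f)$ belong to words in $M(Q)$. The exclusive letters of each $w\in J$ must cancel, so $J\subseteq M(Q)$. The sum in~\eqref{eq:cert} therefore lies in $\Lin_2(Q^\downarrow)$. By (T2) for $T$, it lies in $T(Q^\downarrow)$, and so $f\in T'(Q)$.

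\emph{(T3) and (T4).} Let $f\ne0$ satisfy~\eqref{eq:cert} and have at most two vertex variables. It has at most $K$ letter variables, and these cannot cancel all exclusive letters of a word. So for each $w\in J$, we can select a vertex variable $x_a$ of $f$ such that $a$ is an inner vertex of a strand spelling $w$. Distinct words select distinct vertices.

For every vertex variable $x_a$ of $f$, define a path $Y_a$ from $a$ to an old vertex $a^*$. If $a$ is old, then $Y_a$ is trivial. If $a$ is selected, then $Y_a$ follows its strand to the head. Otherwise $Y_a$ follows its strand back to the tail. For an unselected vertex, $\theta(x_a)=x_{a^*}+y(Y_a)$. For a vertex selected by $w$, on a strand that replaces $g\in P^\downarrow$, we have
\[
\theta(x_a)+\langle w\rangle=x_{a^*}+y(Y_a)+[g].
\]
Since $[g]\in T(P^\downarrow)$, condition~\eqref{eq:cert} says two things: the letter part of $f$ is $\sum_ay(Y_a)$, and $\sum_ax_{a^*}\in T(P^\downarrow)$. As $f\ne0$, it has at least one vertex variable. By (T3) for $T$, it has exactly two, say $x_a$ and $x_b$, and $a^*=b^*$. Hence $f=[Y_a]+[Y_b]=[Y]$, where the symmetric difference $Y$ of $Y_a$ and $Y_b$ is a path from $a$ to $b$.

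If $Y$ lies within one strand, then its letters are distinct, and $f$ contains a letter variable. Otherwise $Y_a$ and $Y_b$ are nontrivial segments of different strands with a common end. These strands spell different words, because they replace the same edge or two edges with different letters. If the words are disjoint, then the letters of $Y$ are distinct, which proves (T4). In general, the words share at most one letter. So the letters of $Y$ could only all cancel if $Y_a$ and $Y_b$ were single edges with the same letter and a common end, which is impossible in a lettered graph. Thus $f$ contains a letter variable in all cases, which proves (T3). \qed

\paragraph{Proof of Lemma~\ref{lem:cycles}.}
Let $p\ge2(L+1)$ be a prime, where $L=2K$, and put $\Sigma=\FF_p\times\{1,\dots,L+1\}$. For $(\alpha,\alpha')\in\FF_p^2$, consider the word of length $L+1$ whose $j$th letter is $(\alpha+\alpha'j,\,j)$. Two such words share at most one letter, and there are $p^2\ge2|\Sigma|$ of them. Assign two of these words to each letter of $\Sigma$, using no word twice, and delete the last letter of one of the two. Now each letter is the parent of a word of length $L$ and of a word of length $L+1$. Formally, the words use a new copy of $\Sigma$.

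We use induction on $m$. If $m\le|\Sigma|$, give all edges distinct letters, and let $T(P)$ be spanned by the $[g]$ with $g\in P$. The letters of an element determine the edges that it is the sum of, which gives (T2) and (T3).

If $m>|\Sigma|\geq 2(L+1)^2$, write $m=m'L+r$ with $0\le r<L\le m'<m$. Take the lettered cycle of length $m'$. Replace $r$ of its edges by the longer word for their letter, and the other edges by the shorter word. Consecutive letters of the resulting cycle differ in their second component. So this is a substitution, and Lemma~\ref{lem:subst} applies.

Finally, let $T$ be a local theory, and add a pendant edge $g$ with a fresh letter at a vertex $a$. We may assume that $a$ is incident with an old edge $g_0$, since isolated vertices can be handled by the same argument with no replacement edge. Let $P^*$ be $P$ with $g$, if present, replaced by $g_0$. Define $T^+(P)$ as the intersection of $\Lin_2(P)$ with $T(P^*)$ if $g\notin P$, and with $T(P^*)+\spn\{[g]\}$ if $g\in P$. Condition (T1) is clear. An element $f\in T^+(P)$ uses $[g]$ exactly if it contains the fresh letter, so (T3) is inherited from $T$. For (T2), let $f\in T^+(P)\cap\Lin_2(Q)$. If $f$ uses $[g]$, then $g\in Q$. After subtracting $[g]$ in that case, we are left with an element of $T(P^*)\cap\Lin_2(Q^*)=T(Q^*)$. Hence $f\in T^+(Q)$. \qed

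\end{document}
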